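\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypotheses}[theorem]{Hypotheses}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\tk}{{\tilde\kappa}}
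\newcommand{\ts}{{\tilde\sigma}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Non-uniqueness of smooth solutions to the two-dimensional Prandtl equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct data for which the two-dimensional nonlinear Prandtl equations have infinitely many solutions, all of class $C^\infty$ up to the wall and up to the initial time. The initial velocity is a strictly increasing shear profile, flat at the wall. The outer flow is uniform in space and arbitrarily close to a constant. Besides the shear flow, there are solutions that depend on the tangential variable at arbitrarily small times.

These solutions arise from an inverse cascade. Small pulses of the outer flow make the layer unstable for short periods. Each period amplifies one band of frequencies, whose Reynolds stress creates the next, lower band. Each band is then dissipated in Gevrey norms before it can meet the following instability.
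\end{abstract}

\maketitle

\section{Introduction}

\noindent
A fluid of small viscosity forms a thin layer along a wall, and the Prandtl equations are meant to predict the motion of this layer from its initial state and from the outer flow. For a spatially uniform outer flow $U_E(t)$ and a shear datum $U_s(y)$ they read
\begin{equation}\label{eq:P}
\begin{cases}
\p_tu+u\p_xu+v\p_yu-\p_y^2u=U_E'(t),\qquad \p_xu+\p_yv=0 &\text{in }(0,T)\times\T\times\R_+,\\
(u,v)|_{y=0}=(0,0),\qquad \lim\limits_{y\to\infty}u=U_E(t),\qquad u|_{t=0}=U_s .
\end{cases}
\end{equation}
The right-hand side is the pressure term given by Bernoulli's law. One solution is the shear flow $(u_s(t,y),0)$, where $\p_tu_s-\p_y^2u_s=U_E'$.

Existence and uniqueness are known in two main settings. The first is Oleinik's class, in which $\p_yu>0$ up to and including the wall \cite{Ol,AWXY,MW}. See \cite{XZ,JLY} for global results and \cite{ZW} for monotone data with a cubic critical point in the interior. The second consists of solutions which are analytic or Gevrey in $x$ \cite{SC,GM,LY}, up to Gevrey class $2$ \cite{DG}.

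Outside these settings, G\'erard-Varet and Dormy \cite{GD} proved that the linearisation at a non-monotonic shear flow is ill-posed in Sobolev spaces (see also \cite{LiuY}). This leads to the failure of Lipschitz dependence for the nonlinear equations \cite{GuoN,GN}. De Anna and Kortum \cite{DK26} recently found Gevrey-$4$ data for which the linearisation at a time-dependent shear flow has no solution.

These results concern two of Hadamard's requirements, existence and continuous dependence. They say nothing about the third. Indeed, the linearisation at a shear flow decouples into one parabolic problem for each frequency, so it has at most one solution however unstable it is. Can two smooth solutions of the nonlinear equations have the same data? To our knowledge this question has been open. We show that they can.

\subsection{Main results}
We write $C_b^\infty$ for the smooth functions that are bounded together with all their derivatives. Our data are small modifications of any profile of the following kind.

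\begin{hypotheses}\label{hyp}
The function $U_*\in C_b^\infty([0,\infty))$ vanishes at $y=0$, and there are $p\in(1,2)$ and $C>0$ such that
\begin{itemize}
\item[(H1)] $U_*'(y)\ge C^{-1}(1+y)^{-p}$ for all $y\geq0$;
\item[(H2)] $|U_*''(y)|\le CU_*'(y)$ for all $y\geq0$.
\end{itemize}
\end{hypotheses}

\noindent An example is $U_*=1-(1+y)^{-3/4}$.

\begin{theorem}\label{thm:main}
Let $U_*$ satisfy Hypotheses~\ref{hyp}, and let $m\in\mathbb N$ and $\varepsilon>0$. There exist $T>0$, $U_s\in C_b^\infty([0,\infty))$ and $U_E\in C^\infty([0,T])$ with the following properties.
\begin{itemize}
\item[(i)] One has $U_s(0)=0$, $0<U_s'\le U_*'$ on $(0,\infty)$, and $U_s'=U_*'$ on $[\varepsilon,\infty)$. Moreover $\|U_E-U_s(\infty)\|_{C^m}\le\varepsilon$.
\item[(ii)] System \eqref{eq:P} has two solutions in $C_b^\infty([0,T]\times\T\times[0,\infty))$: the shear flow $(u_s,0)$, and a solution $(u,v)$ such that $\p_xu\not\equiv0$ on $[0,\delta]\times\T\times\R_+$ for every $\delta>0$.
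\item[(iii)] There is $\mathfrak a\in C^\infty([0,T]\times\T)$ such that $u(t,x,y)-u_s(t,y+\mathfrak a(t,x))$ and all its derivatives are $O(e^{-y})$ as $y\to\infty$.
\end{itemize}
\end{theorem}

\noindent
The translates of $(u,v)$ in $x$ form a continuum of solutions with the same data. Differentiating \eqref{eq:P} in $x$ gives a linear counterpart.

\begin{cor}
The Prandtl equations linearised at $(u,v)$ have a non-zero $C_b^\infty$ solution with zero initial and boundary data, namely $(\p_xu,\p_xv)$.
\end{cor}

\noindent
The datum $U_s$ violates Oleinik's condition only at $y=0$. Thus the positivity of the wall shear cannot be dropped from her uniqueness theorem. Likewise, Gevrey regularity cannot be replaced by $C^\infty$ regularity in a uniqueness theorem without structural assumptions.

Two features of the data are used in an essential way. The outer flow, although almost constant, decelerates at times accumulating at $t=0$. Also, $U_s'$ decays only algebraically, as it does in \cite{MW}, and the rate $p<2$ enters our dissipation estimate. We make no claim for a constant outer flow or for faster decay.

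\subsection{Structure of the proof}
We use times $t_n\downarrow0$ and frequencies $k_n\uparrow\infty$. During $I_n=[t_n,t_{n-1}]$, a band of frequencies near $k_n$ produces a band near $k_{n-1}$ and then disappears.
\begin{itemize}
\item[a)] In Section~\ref{sec:local} we replace $y$ by a coordinate that is transported and diffused by the flow. The equations become local, without any monotonicity assumption.
\item[b)] A pulse of the outer flow leaves behind a multiple of the dipole $yt^{-3/2}e^{-y^2/4t}$. In Section~\ref{sec:dipole} we show that a strong dipole amplifies a mode by an arbitrarily large power of $t$, and that the mode of a weak dipole exerts a non-zero Reynolds stress. The large power is what makes the cascade smooth at $t=0$.
\item[c)] In Section~\ref{sec:shear} we define the shear flow. Once its monotone part dominates the dipole, it damps the frequency $k$ at a rate $|k|^\beta$ with $\beta>1/2$.
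\item[d)] In Sections~\ref{sec:transfer} and~\ref{sec:cascade} we bound from below the transfer between consecutive bands and assemble an approximate solution.
\item[e)] Because $\beta>1/2$, its errors are small in Gevrey class $2$. In Section~\ref{sec:correct} we remove them by Newton's method, and in Section~\ref{sec:proof} we conclude.
\end{itemize}

\begin{remark}\rm
Several ideas come from earlier work. The coordinate in a) generalises Crocco's and is a nonlinear version of the auxiliary unknown of \cite{DG}, which is also used in \cite{DK26}. The instability of the strong dipole is that of \cite{CHT,GD}, and its relation with the harmonic oscillator was found in \cite{DK25}. Passing a solution down a sequence of frequencies goes back to the linear counterexamples of Pli\'s \cite{Pl}. Inverse cascades driven by the quadratic term give non-uniqueness for the Navier--Stokes equations in \cite{CP,CDP}, and self-similar instabilities are used for that purpose in \cite{JS,ABC}. In those works the solutions are singular at the time of branching.
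\end{remark}

\section{A local form of the Prandtl equations}\label{sec:local}

\noindent
Write $U_E=U_s(\infty)-b(t)$ with $b(0)=0$. We replace $(u,v)$ by $(u+b,v)$ evaluated at $(t,x-\int_0^tb,y)$. This removes the right-hand side of \eqref{eq:P} and turns the boundary conditions into $(u,v)|_{y=0}=(b,0)$ and $u\to U_s(\infty)$. We stay in this frame until Section~\ref{sec:proof}.

\begin{lemma}\label{lem:local}
Let $(\mathsf u,\rho)(t,x,\eta)$ be a smooth solution, with $\frac12\le\rho\le2$, of
\begin{equation}\label{eq:local}
\mathsf u_t+\mathsf u\mathsf u_x=\rho^2\mathsf u_{\eta\eta},\qquad
\rho_t+\mathsf u\rho_x-\rho\mathsf u_x=\rho^2\rho_{\eta\eta},\qquad
(\mathsf u,\rho_\eta)|_{\eta=0}=(b,0).
\end{equation}
Put $\mathsf y=\int_0^\eta\rho^{-1}$, $u(t,x,\mathsf y)=\mathsf u$ and $v(t,x,\mathsf y)=\mathsf v:=\mathsf y_t+\mathsf u\mathsf y_x+\rho_\eta$. Then $(u,v)$ is divergence free and equals $(b,0)$ at $y=0$. Both $u$ and the inverse function $\eta(t,x,y)$ are annihilated by $\p_t+u\p_x+v\p_y-\p_y^2$.
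\end{lemma}

\begin{proof}
In the variables $(t,x,\eta)$ one has $\p_y=\rho\p_\eta$, and the material derivative is $\p_t+\mathsf u\p_x+\rho\rho_\eta\p_\eta$. The operator in the statement is therefore $\p_t+\mathsf u\p_x-\rho^2\p_\eta^2$. The divergence is
\[
\mathsf u_x-\rho\mathsf y_x\mathsf u_\eta+\rho\mathsf v_\eta=\mathsf u_x-\rho^{-1}(\rho_t+\mathsf u\rho_x)+\rho\rho_{\eta\eta}=0.\qedhere
\]
\end{proof}

From now on we write $y$ for $\eta$. Primes on functions denote normal derivatives, and $\p^{-1}$ is the primitive vanishing at the wall. Let $U(t,y)$ solve the heat equation with $U(t,0)=b$, and set $D=\p_t+U\p_x-\p_y^2$. With $\mathsf u=U+z$, $\rho=1+\theta$ and $\psi=(z,\theta)$, System \eqref{eq:local} becomes
\begin{equation}\label{eq:psi}
\cP\psi=\cN(\psi):=\cQ(\psi)+\theta^2\psi'',\qquad z|_{y=0}=\theta'|_{y=0}=0,
\end{equation}
where
\[
\cP\psi=(Dz-2U''\theta,\ D\theta-z_x),\qquad
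\cQ(\psi)=(-zz_x+2\theta z''+U''\theta^2,\ \theta z_x-z\theta_x+2\theta\theta'').
\]
The boundary conditions in \eqref{eq:psi} are always understood. A change of the label $\eta$ is described, at the linear level, by $\cG\Theta:=(-U'\Theta,\Theta')$. One checks directly that
\begin{equation}\label{eq:gauge}
\cP\cG\Theta=\cG D\Theta .
\end{equation}

\begin{lemma}\label{lem:id}
Let $\cP\psi=0$. Put $\Theta=\p^{-1}\theta$, $w=z+U'\Theta$, $w^\perp=-\p^{-1}w_x$ and $\cF=2\theta z''+3U''\theta^2+U'(\theta^2)'$. Then
\begin{gather}
D\Theta=-w^\perp,\qquad Dw+U'w^\perp=0,\label{eq:w}\\
\cQ(\psi)=\cP(0,\theta^2)+\cG\big((\theta^2)'\big)+\big(\cF-zz_x,\ -(z\theta)_x\big),\label{eq:normal}\\
\cF=-w^\perp w'-D\big(\Theta w'-\tfrac12U''\Theta^2\big).\label{eq:stress}
\end{gather}
\end{lemma}

\begin{proof}
We use $D(fg)=fDg+gDf-2f'g'$ and $DU'=DU''=0$. We have $(D\Theta)'=D\theta+U'\Theta_x=w_x$, and $D\Theta=0$ at the wall. This gives \eqref{eq:w}. Identity \eqref{eq:normal} follows from $D(\theta^2)=2\theta z_x-2(\theta')^2$. Finally $Dw'=-U''w^\perp$, so that
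\[
D\big(\Theta w'-\tfrac12U''\Theta^2\big)=-w^\perp w'-2\theta w''+U''\theta^2+2U'''\Theta\theta .
\]
Substituting $w''=z''+U'''\Theta+2U''\theta+U'\theta'$ gives \eqref{eq:stress}.
\end{proof}

\noindent By \eqref{eq:w}, $w$ solves the usual linearised Prandtl equation. We call it the \emph{physical part} of $\psi$.

For a mode $\psi(t,y)e^{ikx}$ with $k\ne0$ we use the similarity variables
\[
\tau=\log t,\qquad Y=y/\sqrt t,\qquad \Psi=(Z,\theta)=(iktz,\theta),\qquad V=ktU .
\]
We call $V$ the \emph{potential}. The equation $\cP\psi=0$ becomes
\begin{equation}\label{eq:sim}
\p_\tau\Psi=\cA\Psi+\cB(V)\Psi,\qquad \cA=\p_Y^2+\tfrac Y2\p_Y,\qquad
\cB(V)=\begin{pmatrix}1-iV&2iV''\\1&-iV\end{pmatrix}.
\end{equation}
Let $X_\gamma=\{\Psi:e^{\gamma Y^2}\Psi\in L^2(\R_+)\}$ and $X=X_{1/8}$. Conjugation by $e^{Y^2/8}$ turns $\cA$ into $\p_Y^2-Y^2/16-1/4$. So $\cA$ is self-adjoint on $X$ with compact resolvent. Its Dirichlet eigenvalues are $-1,-2,\dots$ and its Neumann eigenvalues are $-\frac12,-\frac32,\dots$

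\section{The unstable modes of the dipole flow}\label{sec:dipole}

\noindent
In this section $k=1$. Put
\[
E=e^{-Y^2/4},\qquad F=YE,\qquad u_{\rm dip}(t,y)=t^{-1}F(y/\sqrt t),\qquad \cL_\kappa=\cA+\cB(\kappa F).
\]
For $U=\kappa u_{\rm dip}$, Equation \eqref{eq:sim} is $\p_\tau\Psi=\cL_\kappa\Psi$. We call an eigenvalue $\sigma(\kappa)$ of $\cL_\kappa$ \emph{dominant} if it is algebraically simple and all other eigenvalues have smaller real part. We denote its eigenfunction by $e_\kappa$. The semigroup is compact and analytic, so $e^{\tau(\cL_\kappa-\sigma(\kappa))}$ then converges exponentially to a projection onto $\mathbb Ce_\kappa$. For $\kappa=0$ we have $\sigma(0)=0$, $e_0=(F,-\cA^{-1}F)$, and
\begin{equation}\label{eq:L0}
e^{\tau\cL_0}\Psi=\Big(\frac1{2\sqrt\pi}\int_0^\infty YZ\,dY\Big)e_0+O(e^{-\tau/2})\|\Psi\|_X .
\end{equation}
The next result is proved in the Appendix.

\begin{prop}\label{prop:large}
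For all large $\kappa$, the operator $\cL_\kappa$ has a dominant eigenvalue, and $\Re\sigma(\kappa)/\sqrt\kappa$ has a positive limit as $\kappa\to\infty$. In particular, for all large $\kappa$,
\begin{equation}\label{eq:harm}
\Re\sigma(j\kappa)\le j^{3/4}\Re\sigma(\kappa),\qquad j=0,1,2,\dots
\end{equation}
\end{prop}

For small $\kappa$, perturbation theory gives a dominant eigenvalue and an eigenfunction which are analytic in $\kappa$, and $e^{\tau(\cL_\kappa-\sigma(\kappa))}$ is bounded uniformly in $\tau$ and $\kappa$. The term $\cF$ leads to the expressions
\[
\cR_V(\Psi_1,\Psi_2)=2(\bar\theta_2Z_1''-\theta_1\bar Z_2'')+6iV''\theta_1\bar\theta_2+2iV'(\theta_1\bar\theta_2)',\qquad
\Gamma(\kappa)=\int_0^\infty Y\cR_{\kappa F}(e_\kappa,e_\kappa)\,dY .
\]

\begin{prop}\label{prop:small}
There are $c_1,c_2>0$ such that $\Gamma(\kappa)=ic_1\kappa+O(\kappa^2)$ and $\Re\sigma(\kappa)=c_2\kappa^2+O(\kappa^3)$ as $\kappa\to0$.
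\end{prop}

\begin{proof}
The physical part of the eigenmode is $w=-it^{\sigma-1}f(Y)$. By \eqref{eq:w},
\[
\sigma f=(\cA+1)f-i\kappa Bf,\qquad Bf=Ff-F'\p^{-1}f,\qquad f(0)=0 .
\]
We normalise $e_\kappa$ by $\int Yf=\int YF=2\sqrt\pi$ and expand
\[
f=F-i\kappa f_1+O(\kappa^2),\qquad \sigma=-i\kappa\sigma_1-\kappa^2\sigma_2+O(\kappa^3).
\]
Integration by parts gives $\int Y(\cA+1)f=0$ and $\int YBf=\int(2Y^2+2)Ef$. Hence $\sigma_1=3/\sqrt\pi$, the function $f_1$ is real, and
\[
(\cA+1)f_1=\sigma_1F-BF,\qquad \int Yf_1=0,\qquad 2\sqrt\pi\,\sigma_2=\int\big[(2Y^2+2)E-\sigma_1Y\big]f_1 .
\]
Write $f_1=Fr$. The function $J=YFr'$ vanishes at $0$ and at $\infty$, and
\[
J'=Y(\cA+1)f_1=F\,\big[\sigma_1Y-(2E-2+Y^2)\big].
\]
The function $2E-2+Y^2$ is strictly convex, vanishes to second order at $0$ and grows quadratically. So $J'$ is first positive and then negative. Therefore $J>0$, and $r$ is strictly increasing.

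It follows that $\int rg>0$ whenever $g$ has integral zero and changes sign once, from negative to positive. This applies to $g=F(2-4E)$. It also applies to $g=F[\sigma_1Y-(2Y^2+2)E]$, because $(Y+Y^{-1})E$ is decreasing. We obtain $\int(2-4E)f_1>0$ and $c_2=-\sigma_2>0$.

Now apply \eqref{eq:stress} to the sum of the eigenmode and its conjugate. Average in $x$, multiply by $y$ and integrate, at $t=1$. The left-hand side gives $-i\Gamma(\kappa)$. The first term on the right gives the integral of the average of $w^\perp w$, which is
\[
-2\int\Im\big(f\,\p^{-1}\bar f\,\big)=2\kappa\int\big(f_1\p^{-1}F-F\p^{-1}f_1\big)+O(\kappa^2)=2\kappa\int(2-4E)f_1+O(\kappa^2).
\]
The function $\Theta w'-\frac12U''\Theta^2$ vanishes at the wall, and the first moment of its average is a bounded multiple of $t^{2\Re\sigma}$. The last term in \eqref{eq:stress} thus contributes $O(\Re\sigma)=O(\kappa^2)$.
\end{proof}

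We switch between dipoles by moving the wall. The function
\[
K[h](t,y)=\int_0^th(t')\,u_{\rm dip}(t-t',y)\,dt'
\]
solves the heat equation with wall value $2\sqrt\pi\,h$. Let $\Sigma=\{s+i\delta:s\ge0,\ |\delta|\le\frac1{10}\min(s,1)\}$. For $h\in C_c^\infty(\R_+)$, the potential of $K[h]$ is holomorphic in $Y$. It is $O(e^{-s^2/5})$ on $\Sigma$, together with its derivatives; near the wall one uses $K[h]''=K[\p_th]$. It differs from $(\int h)F$ by $O(e^{-\tau}e^{-s^2/5})$ in the same sense. Replacing $h$ by $\lambda^{-1}h(\cdot/\lambda)$ translates the potential in $\tau$.

Suppose that $\|V-\kappa F\|_{C^2}=O(e^{-\tau})$ and that $\cL_\kappa$ has a dominant eigenvalue. By Duhamel's formula and Gronwall's lemma, every solution of \eqref{eq:sim} satisfies $e^{-\sigma(\kappa)\tau}\Psi(\tau)\to\mathfrak c\,e_\kappa$ in $X$. The number $\mathfrak c$ is a continuous linear functional of $\Psi(\tau_0)$, and this functional is not zero if $\tau_0$ is large. If $\mathfrak c\neq0$ we say that $\Psi$ \emph{locks onto} $e_\kappa$.

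\begin{prop}\label{prop:pulses}
Let $\kappa$ be large.
\begin{itemize}
\item[(i)] There is a real $h_{\rm on}\in C_c^\infty((1,\infty))$, with integral $\kappa$, such that for $U=K[h_{\rm on}]$ the solution with $\Psi(0)=e_0$ locks onto $e_\kappa$.
\item[(ii)] For every sufficiently small $\tk>0$ there is a real $h_{\rm off}\in C_c^\infty((1,\infty))$, with integral $\tk-\kappa$, such that for $U=\kappa u_{\rm dip}+K[h_{\rm off}]$ the solution with $\Psi(0)=e_\kappa$ locks onto $e_\tk$.
\end{itemize}
\end{prop}

\begin{proof}
We recall the log-convexity argument of \cite{AN}. Let $\p_\tau g=-Hg+B(\tau)g$, with $H\ge0$ self-adjoint and $B(\tau)$ bounded. Then $q=\br{Hg,g}/\|g\|^2$ satisfies
\begin{equation}\label{eq:logconv}
\p_\tau q\le\tfrac12\|B\|^2,\qquad \p_\tau\log\|g\|\ge-q-\|B\| .
\end{equation}
Hence non-zero solutions never vanish. Applied to the adjoint equation, this shows that the propagators have dense range.

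(i) The physical part of the eigenmode $e_\kappa$ is not zero. Otherwise \eqref{eq:w} would give $D\Theta=0$, while $\|\Theta(t)\|_\infty$ is a positive multiple of $t^{\Re\sigma+1/2}$, against the maximum principle. So a solution fails to lock exactly when $\|w(t)\|_{L^2(dy)}=o(t^{\Re\sigma-3/4})$. This condition does not depend on the origin of time.

Take any $h\in C_c^\infty((1,2))$ with integral $\kappa$. By density of the range, $\mathfrak c$ is a non-zero functional of the state at $t=1$. It vanishes on the states $(0,\theta)$, for which $w\equiv0$. The functions $u_{\rm dip}(1-t',\cdot)$, $0\le t'<\frac12$, span a dense subspace of $L^2(e^{y^2/4}dy)$, by uniqueness for the Laplace transform. Hence, for some such $t'$, the solution which for $t\leq1$ is the self-similar solution $e_0$ delayed by $t'$ has $\mathfrak c\ne0$. We move the origin of time to $t'$ and rescale.

(ii) We first treat $\tk=0$. Take $h\in C_c^\infty((1,2))$ with integral $-\kappa$. The profile $f=itw$ solves
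\[
\p_\tau f=(\cA+1)f-i(Vf-V'\p^{-1}f),
\]
and the last operator has norm $O(e^{-\tau})$. Locking onto $e_0$ means that $M:=\lim_{t\to\infty}\int yw\,dy\neq0$. By \eqref{eq:logconv}, $f$ never vanishes and its quotient $q$ is bounded. So $f(\tau_j)/\|f(\tau_j)\|$ converges to some $f_*\ne0$ along a sequence $\tau_j\to\infty$.

We claim that there is a real $g\in C_c^\infty((1,\infty))$ of integral zero such that $M\ne0$ for the problem $U=K[g]$, $w(1)=f_*$. If $\int yf_*\neq0$, take $g=0$. Otherwise the Dirichlet heat flow of $f_*$ is
\[
w_*=\int_0^\infty e^{-\xi^2(t-1)}\sin(\xi y)\hat f(\xi)\,d\xi,\qquad \hat f(\xi)=O(\xi^3)\text{ as }\xi\to0 .
\]
By \eqref{eq:w}, $\frac d{dt}\int yw=-i\int U(2yw+\p^{-1}w)$. We also have
\[
\int_0^\infty e^{-\xi^2t}u_{\rm dip}\,dt=2\sqrt\pi e^{-\xi y},\qquad
\int_0^\infty e^{-\xi y}\Big(2y\sin\xi y+\frac{1-\cos\xi y}\xi\Big)dy=\frac3{2\xi^2}.
\]
So the derivative of $M$ at $0$ in the direction $g$ is
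\[
-3i\sqrt\pi\int g(t)\mathcal J(t)\,dt,\qquad \mathcal J(t)=\int_0^\infty e^{-\xi^2(t-1)}\xi^{-2}\hat f(\xi)\,d\xi .
\]
The function $\mathcal J$ is not identically zero and tends to zero at infinity, so it is not constant. The derivative is therefore non-zero for some $g$ of integral zero, and the claim follows.

Add $e^{-\tau_j}g(e^{-\tau_j}\cdot)$ to $h$. The limit $M$ depends continuously on the initial profile and on the perturbing operator in $L^1(d\tau)$. So $M\neq0$ for large $j$, which settles $\tk=0$. Finally add $\tk$ times a fixed bump of integral one. The coefficient $\mathfrak c$ is a uniform limit of continuous functions of $\tk$, so it remains non-zero for small $\tk$.
\end{proof}

\section{The shear flow and its propagator}\label{sec:shear}

\subsection{The parameters}
Let $\beta=2/(2+p)\in(\frac12,\frac23)$. Fix an integer $A\ge16$ and $\beta'$ with $\frac12<\beta'<\beta(1-2/A)$. Put
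\[
L_n=8A^n,\qquad t_n=e^{-L_n},\qquad T_n=t_n^{3/4},\qquad I_n=[t_n,t_{n-1}],\qquad T=t_{n_0-1}.
\]
The construction depends on $n_0$ and on a sequence of integers $(N_n)_{n\ge n_0}$ with
\[
N_{n_0}=4(m+5),\qquad N_{n+1}-N_n\in\{0,1\},\qquad N_n\to\infty .
\]
Let $\mathsf N$ be the non-decreasing function which vanishes on $(-\infty,L_{n_0-1}]$, equals $N_n$ on $[L_{n-1}+1,L_n]$, and interpolates by a fixed smooth step. Define
\[
\phi(y)=\exp\Big(-\int_0^{\log y^{-2}}\mathsf N\Big),\qquad U_s=\p^{-1}(\phi U_*'),\qquad
\mu(t)=t^{3/2}\phi(\sqrt t),\qquad k_n=\big\lceil1/\mu(t_n^{1/2})\big\rceil .
\]
The function $\phi$ is smooth, non-decreasing, flat at $0$, and equal to $1$ for $y\ge\sqrt T$. It satisfies $\phi'\le CT^{-1/2}$. The function $L\mapsto-\log\mu(e^{-L})$ is convex and vanishes at $0$. Hence
\begin{equation}\label{eq:k}
t_n^{-N_n/4}\le k_n\le t_n^{-N_n},\qquad k_{n-1}\le2k_n^{1/A},\qquad \mu(t_{n-1})\ge k_n^{-2/A}.
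\end{equation}
Also $\frac32\le t\p_t\mu/\mu\le N_n+\frac32$ for $t\ge t_n$.

To each $N$ we shall attach numbers $P,\kappa,\tk$ and the pulses $h_{\rm on},h_{\rm off}$ of Proposition~\ref{prop:pulses}. On $I_n$ we use those attached to $N=N_n$. Let $U^0$ be the Dirichlet heat flow of $U_s$, and set
\begin{equation}\label{eq:U}
h(t)=\sum_{n\ge n_0}\frac1{k_n}\Big[\frac1{t_n}h_{\rm on}\Big(\frac t{t_n}\Big)+\frac1{T_n}h_{\rm off}\Big(\frac t{T_n}\Big)\Big],\qquad
U=U^0+K[h],\qquad b=2\sqrt\pi\,h .
\end{equation}
Thus the frequency $k_n$ sees the dipole $\kappa$ on $[t_n,T_n]$, the dipole $\tk$ on $[T_n,t_n^{1/2}]$, and mainly $U^0$ afterwards.

\smallskip\noindent\emph{Constants.} On $I_n$, the constants $C,c>0$ depend only on $U_*$, $A$, $\beta'$ and $N=N_n$. They do not depend on $P,\kappa,\tk$ or the pulses. Constants $C_*$ may depend on these too. We write $a\preceq a'$ for $a\le t_n^{-C}a'$. Let $C(N)$ be a non-decreasing bound for the finitely many exponents $C$ which occur in this way. The choices are made in the following order.
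\begin{enumerate}
\item Choose $P(N)\ge N^2+100A\,C(N+1)$, non-decreasing, and put $\epsilon_n=t_n^{P(N_n)}$. The losses $t_n^{-C}$ on $I_n$ and $t_{n+1}^{-C}$ on $I_{n+1}$ are then at most $\epsilon_n^{-1/100}$.
\item Choose $\kappa(N)$ so large that Propositions~\ref{prop:large} and~\ref{prop:pulses} apply and $\Re\sigma(\kappa)\ge100A\,P(N+1)$. Then
\begin{equation}\label{eq:G}
G_n:=(T_n/t_n)^{\Re\sigma(\kappa)}\ge\epsilon_{n+1}^{-25}.
\end{equation}
\item Choose $\tk(N)\in(0,1)$ so small that Proposition~\ref{prop:pulses} applies, that $0<\Re\sigma(\tk)<1$, and that $|\Gamma(\tk)|/(2\Re\sigma(\tk))$ exceeds the constant $C$ in \eqref{eq:total} by $2$. Proposition~\ref{prop:small} allows this. Then fix the pulses.
\item Every statement about $I_n$ below holds for $n\ge n_*(N_n)$, where $n_*(N)$ does not depend on $n_0$ or on the sequence. Likewise, $o(1)$ refers to $n\to\infty$ at fixed $N$. Take $n_0$ large and let $N_n$ increase so slowly that $n\ge n_*(N_n)$ for all $n\ge n_0$.
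\end{enumerate}
Our first requirement on $n_*$ is that $h_{\rm on},h_{\rm off}$ have $C^N$ and $L^1$ norms at most $t_n^{-1/8}$ and are supported in $(1,t_n^{-1/8})$. By \eqref{eq:k}, $h$ is then smooth and flat at $0$, and $\|h\|_{C^m}\to0$ as $n_0\to\infty$. In particular $U\in C_b^\infty$. Moreover, the pulses before $t_n$ are supported in $t\le t_n/2$ and have total mass at most $k_n^{-2}$.

\subsection{Growth and dissipation}
Let $S_k$ be the propagator of \eqref{eq:sim} for the flow \eqref{eq:U}, and split $V=V^0+V^1$ according to \eqref{eq:U}. A \emph{step} is an interval $[\tau_0,\tau_1]\subset\log I_n$ of length $\Delta\le1$. On a step, let $M_0=|k|\mu(e^{\tau_0})$, and let $M_1\geq1$ be such that
\[
|V^1|+|\p_YV^1|+|\p_Y^2V^1|\le M_1e^{-s^2/5}\quad\text{on }\Sigma .
\]
We can always take $M_1=1+C_*|k|/k_n$. For $t\ge C_*T_n$ we can take $M_1=1+C|k|/k_n$.

\begin{prop}\label{prop:S}
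Fix $\frac1{10}\le\gamma_1<\gamma_0\le\frac15$, or let $\Delta=1$ and $(\gamma_0,\gamma_1)=(\frac19,\frac17)$. Then
\[
\|S_k(\tau_1,\tau_0)\|_{X_{\gamma_0}\to X_{\gamma_1}}\le C(M_0+M_1)^{1/2}\exp\Big(C\sqrt{\Delta M_1}-c\Delta M_0^\beta\,\mathbf 1_{\{M_0\ge C_1M_1\}}\Big),
\]
where $C_1$ is a constant of type $C$. For $\Delta=1$ the factor $(M_0+M_1)^{1/2}$ can be omitted.
\end{prop}

\begin{proof}
By conjugation we may assume $k>0$.

\emph{Step 1: the monotone part.} Let $\omega$ be the even extension of $U_s'$. We have $y\phi'\le2N\phi$ for $y\ge\sqrt{t_n}$. With (H2) this gives
\[
\omega(\tilde y)\le Ce^{C|y-\tilde y|/\sqrt t}\,\omega(y+\sqrt t),\qquad t\in I_n,\ y\ge0,\ \tilde y\in\R,
\]
and $\omega(\tilde y)\ge c\,\omega(y+\sqrt t)$ if $\sqrt t\le\tilde y-y\le2\sqrt t$. Put $\Omega(s)=ke^{3\tau_0/2}\omega(e^{\tau_0/2}(1+s))$. Since $\p_yU^0$ is the convolution of $\omega$ with the heat kernel, we obtain, for $s\ge0$ and $|\delta|\le1$,
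\begin{equation}\label{eq:Om}
\begin{gathered}
\p_YV^0(\tau,s)\ge c\,\Omega(s),\qquad (|\p_YV^0|+|\p_Y^2V^0|)(\tau,s+i\delta)\le C\Omega(s),\\
|\Omega'|\le C\Omega,\qquad cM_0(1+s)^{-p}\le\Omega(s)\le CM_0(1+s)^{2N}.
\end{gathered}
\end{equation}

\emph{Step 2: a complex deformation.} We use a time-dependent form of the method of \cite{AC}. Let $d$ be smooth, with $0\le d'\le1$, $d(s)=s$ near $0$ and $d=1$ on $[2,\infty)$. Put
\[
\vartheta=\frac{\tau-\tau_0}\Delta,\qquad r=(\vartheta(1-\vartheta))^{3/4},\qquad Y(\tau,s)=s+\zeta r\sqrt\Delta\,d(s/\sqrt\Delta).
\]
For $\zeta$ in a small complex disc, consider
\begin{equation}\label{eq:def}
\p_\tau\Phi=(Y_s^{-1}\p_s)^2\Phi+(Y/2+Y_\tau)Y_s^{-1}\p_s\Phi+\cB(V(\tau,Y))\Phi,\qquad\Phi(\tau_0)=\Psi(\tau_0),
\end{equation}
with the usual boundary conditions. This system is uniformly parabolic, $\cB$ is bounded for fixed $k$, and $Y_\tau\in L^2_\tau L^\infty_s$. Its variational solution in $X_{1/10}$ depends holomorphically on $\zeta$. For real $\zeta$ it is $\Psi(\tau,Y(\tau,s))$, and so $\Phi(\tau_1)=\Psi(\tau_1)$. This identity therefore holds on the whole disc.

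Take $\zeta=-i\epsilon$, where $\epsilon=c_0$ if $M_0\ge C_1M_1$ and $\epsilon=c_0M_1^{-1/2}$ otherwise. Then $Y=s-i\delta$, with $\delta$ comparable to $\epsilon r\min(s,\sqrt\Delta)$. If $c_0$ is small, \eqref{eq:Om} gives
\[
\Re(iV(\tau,Y))=\int_0^\delta\Re\p_YV(\tau,s-i\tilde\delta)\,d\tilde\delta\ge\delta\big(c\,\Omega-M_1e^{-s^2/5}\big).
\]
If $M_0\ge C_1M_1$ with $C_1$ large, the negative term is absorbed by the positive one.

\emph{Step 3: the energy.} Let $\gamma(\tau)$ be affine with $\gamma(\tau_1)=\gamma_1$. Take $\gamma(\tau_0)=(\gamma_0+\gamma_1)/2$ in the first case of the statement, and $\gamma(\tau_0)=\frac1{10}$ in the second. In both cases $\gamma-4\gamma^2-\p_\tau\gamma\ge c/\Delta$. Put
\[
\mathsf m=(M_1+\Omega)^{1/2},\qquad g=e^{\gamma s^2}(\Phi_1,\mathsf m\Phi_2).
\]
We have $|V''|\le C\mathsf m^2$ and $|\mathsf m'|\le C\mathsf m$. Also $Y_s=1$ for $s\ge2\sqrt\Delta$, and $|Y_{ss}|+|Y_\tau|\le C(1+|r_\vartheta|)/\sqrt\Delta$. Integration by parts in \eqref{eq:def} yields
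\[
\frac d{d\tau}\|g\|^2+c\int\Big(|g_s|^2+\frac{s^2}\Delta|g|^2+\delta\Omega|g|^2\Big)
\le C\int\Big(\mathsf m+\sqrt{\Delta M_1}+\frac{1+r_\vartheta^2}\Delta\Big)|g|^2 .
\]
Distinguishing $s\le1$ and $s\ge1$, we see that
\[
C\mathsf m\le\tfrac c2\delta\Omega+C(M_0+M_1)^{1/2}+C(\epsilon r\sqrt\Delta)^{-1}.
\]
Both $r_\vartheta^2$ and $1/r$ are integrable in $\vartheta$. So $\log\|g\|$ increases by at most $C+C\sqrt{\Delta M_1}+C\Delta\sqrt{M_0}$ over the step. This is the required bound if $M_0<C_1M_1$.

If $M_0\ge C_1M_1$ we also use that, for every $a>0$,
\begin{equation}\label{eq:ground}
\int|g_s|^2+\Big(\frac{s^2}\Delta+\frac{a\min(s,\sqrt\Delta)}{(1+s)^p}\Big)|g|^2\ge\Big(ca^\beta-\frac C\Delta\Big)\|g\|^2 .
\end{equation}
To prove this we may assume $a^\beta\ge1/\Delta$, so that $a\geq 1$ and $a^{-1/3}\le\sqrt\Delta$. On $[a^{-1/3},1]$ the coefficient of $|g|^2$ is at least $ca^{2/3}$. On $[1,\infty)$ it is at least
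\[
c(s^2/\Delta)^{1-\beta}(a\sqrt\Delta\,s^{-p})^\beta=ca^\beta\Delta^{3\beta/2-1}\ge ca^\beta .
\]
Poincar\'e's inequality on $[0,2a^{-1/3}]$ handles the remaining interval. With $a=crM_0$, \eqref{eq:ground} adds $C-c\Delta M_0^\beta$ to the exponent. This absorbs $C\Delta\sqrt{M_0}$ because $\beta>\frac12$.

Finally $1\le\mathsf m\le C(M_0+M_1)^{1/2}(1+s)^N$ and $\gamma(\tau_0)<\gamma_0$, which gives the stated norm bound. For $\Delta=1$ the exponential absorbs the prefactor.
\end{proof}

\begin{cor}\label{cor:comp}
On a step of length one, let $V^*$ be another potential, with propagator $S^*$. Suppose that $M_0$, $M_1$ and $\|V^*\|_{C^2}$ are at most $M$, and that $|V-V^*|+|(V-V^*)''|\le\delta(1+Y)^{2N+1}$. Then $\|S_k-S^*\|_{X\to X}\le C_M\delta^{1/3}$.
\end{cor}

\begin{proof}
By Duhamel's formula the difference is $O(\delta)$ from $X$ to $X_{1/10}$. Both propagators are bounded from $X$ to $X_{1/7}$; for $S^*$ this is the energy estimate without deformation. Now interpolate.
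\end{proof}

We pass to many steps by the following elementary fact. If all consecutive products of operators $S_j^*$ have norm at most $M\ge1$, and $\|S_j-S_j^*\|\le\delta_j$, then
\begin{equation}\label{eq:prod}
\|S_j\cdots S_i-S_j^*\cdots S_i^*\|\le M\big(e^{M(\delta_i+\dots+\delta_j)}-1\big).
\end{equation}
We apply it after dividing each factor by $e^\sigma$, where $\sigma$ is the relevant dominant eigenvalue.

\subsection{Parabolic regularity}\label{ss:reg}
Let $\cH^j$ be the space of functions on $I_n\times\R_+$ with $\p_t^a\p_y^{a'}f\in L^2$ for $2a+a'\le2j$. The space $\cH^1$ is an algebra, and $\cH^2\subset C_tH^3_y$. A subscript $\gamma$ on $\cH^j$ or $H^j$ means that each derivative is weighted by $e^{\gamma y^2/t}$.

All states at the times $t_n$ will satisfy $z=z''=\theta'=0$ at the wall. The first component of every source will vanish at the two corners of $I_n\times\R_+$. These are the compatibility conditions under which the heat equation with data in $H^3$ and source in $\cH^1$ is solvable in $\cH^2$ \cite[Chapter~4]{LM}. All terms of \eqref{eq:psi} respect them, because $U''(t,0)=\p_tb$ vanishes at the corners.

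We use the local form of the $\cH^2$ estimate on cells whose size is a power of $t_n$. For $\cP\psi=f$ at a frequency $|k|\preceq1$, and for $\gamma<\tilde\gamma$, it gives
\begin{equation}\label{eq:reg}
\|\psi\|_{\cH^2_\gamma}\preceq\|\psi\|_{\cH^0_{\tilde\gamma}}+\|f\|_{\cH^1_{\tilde\gamma}}+\|\psi(t_n)\|_{H^3_{\tilde\gamma}} .
\end{equation}
Near $t_{n-1}$, only the norms of $\psi$ and $f$ near $t_{n-1}$ are needed. These estimates and the product estimates remain valid with an additional weight $e^{\lambda(t)}$ such that $|\p_t\lambda|\preceq1$, since such a weight is comparable to a constant on each cell.

\section{The transfer to a lower frequency}\label{sec:transfer}

\noindent
The following property of a mode is reproduced from one interval to the next.

\begin{definition}
A state $\psi$ at time $t_n$ and frequency $k$ is \emph{prepared with amplitude} $a\in\mathbb C\setminus\{0\}$ if $\psi=\psi^\flat+\cG\Theta$, where $\Theta(0)=0$ and
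\[
\|\Psi^\flat-ae_0\|_X\le|a|/n,\qquad \|\psi\|_{H^3_{1/8}}+\|\Theta\|_{H^1_{1/8}}\le\epsilon_n^{-1/10}|a| .
\]
Here $\Psi^\flat$ is $\psi^\flat$ in similarity variables.
\end{definition}

\begin{lemma}\label{lem:wave}
Let $k_n\le k\le k_n+2k_{n-1}$, and let $\Psi$ be the linear solution on $I_n$ issued from a prepared state of amplitude $a$. Write $L=L_n$, $s=\tau+L/2$ and $\ts=\sigma(\tk)$. There is $\alpha\in\mathbb C$ with $G_n|a|\preceq|\alpha|\preceq G_n|a|$ such that, at integer values of $\tau$,
\begin{equation}\label{eq:wave}
\begin{aligned}
\|\Psi\|_X&\le C_*|\alpha|e^{-\Re\ts L/8},&& s\le-L/8,\\
\|\Psi-\alpha e^{\ts s}e_\tk\|_X&\le|\alpha|e^{\Re\ts s}\big(Ce^{s/2}+o(1)\big),&& -L/8\le s\le0,\\
\|\Psi\|_X&\le C|\alpha|\exp(-cM_0^\beta),\quad M_0\ge e^{3s/2},&& s\ge0 .
\end{aligned}
\end{equation}
The same bounds hold on the unit steps in $L^2_\tau H^2_Y\cap L^\infty_\tau H^1_Y$, with the weight $e^{Y^2/10}$. Moreover $G_n|a|\preceq\|\psi(T_n)\|_{L^2}$.
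\end{lemma}

\begin{proof}
By \eqref{eq:gauge}, the part $\cG\Theta$ evolves through $D\Theta=0$ with a Dirichlet condition. The weighted energy estimates for $\Theta$ and $\Theta'$ show that it remains $\preceq\epsilon_n^{-1/10}|a|$ in $X$. By \eqref{eq:G} it is at most $G_n^{1/2}|a|$.

On $[-L,-3L/4]$ we have $M_0\le3t_n^{3/8}$ and $k/k_n=1+O(t_n^c)$. So the potential is within $\delta=C_*t_n^c$ of that of Proposition~\ref{prop:pulses}(i), translated in $\tau$. Corollary~\ref{cor:comp} and \eqref{eq:prod} give
\[
\Psi(-3L/4)=a\,\mathfrak c_{\rm on}e^{\sigma(\kappa)L/4}\big(e_\kappa+o(1)\big),\qquad\mathfrak c_{\rm on}\neq0,
\]
and $\|\Psi\|_X\le C_*G_n|a|$ up to that time. This proves the last assertion.

On $[-3L/4,-5L/8]$ we compare in the same way with Proposition~\ref{prop:pulses}(ii), whose coefficient is $\mathfrak c_{\rm off}\neq0$. Put $\alpha=a\,\mathfrak c_{\rm on}\mathfrak c_{\rm off}\,e^{(\sigma(\kappa)+\ts)L/4}$. We obtain the first line of \eqref{eq:wave}, and $\Psi=\alpha e^{\ts s}(e_\tk+o(1))$ at $s=-L/8$.

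From then on $M_1\le C$. For $s\le0$ we have $M_0\le3e^{3s/2}$, so the potential is within $Ce^{3s/2}+C_*t_n^c$ of $\tk F$. The second line follows from Corollary~\ref{cor:comp} and \eqref{eq:prod}. For $s\ge0$ the condition $M_0\ge C_1M_1$ holds after at most $C$ steps, and Proposition~\ref{prop:S} gives the third line.

The bounds on unit steps follow from Proposition~\ref{prop:S} and the local parabolic estimates in similarity variables. Powers of $Y$ are absorbed by the loss of weight, and powers of $M_0$ by the exponential. For the second line we apply these estimates to the difference, which solves the equation of $\cL_\tk$ with source $(\cB(V)-\cB(\tk F))\Psi$. On the first step we use the $H^3$ bound of the datum.
\end{proof}

\begin{prop}\label{prop:transfer}
Let $n>n_0$, $k_{n-1}\le l\le2k_{n-1}$ and $k=k_n+l$. Let $\psi_1,\psi_2$ be linear solutions on $I_n$ at the frequencies $k$ and $k_n$, issued from prepared states with amplitudes $a_1,a_2$. Let $\chi$ be the solution at frequency $l$ with $\chi(t_n)=0$ whose source $\cP\chi$ is the coefficient of $e^{ilx}$ in $\cQ(\psi_1e^{ikx}+\bar\psi_2e^{-ik_nx})$. Then $\chi(t_{n-1})$ is prepared with an amplitude $BG_n^2a_1\bar a_2$, where $1\preceq|B|\preceq1$.
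\end{prop}

\begin{proof}
Let $\alpha_1,\alpha_2$ be given by Lemma~\ref{lem:wave}. Following \eqref{eq:normal} and \eqref{eq:gauge}, write
\[
\chi=(0,2\theta_1\bar\theta_2)+\cG\Theta+\chi^\flat,\qquad D\Theta=2(\theta_1\bar\theta_2)',\qquad\Theta|_{y=0}=\Theta|_{t=t_n}=0 .
\]
Each term satisfies the boundary conditions. In the similarity variables of the frequency $l$, the source of $\chi^\flat$ is $\frac lk\mathcal S$, where
\[
\mathcal S=\big(\cR_V(\Psi_1,\Psi_2),\ \theta_1\bar Z_2-Z_1\bar\theta_2\big)+O(l/k).
\]
Here $V$ is the potential of the frequency $k$. The remainder is a combination of $Z_1\bar Z_2$, $\theta_1\bar Z_2$ and $\theta_1\bar Z_2''$ with coefficients $O(l/k)$.

By Lemma~\ref{lem:wave}, $\int\|\mathcal S\|_{X_{1/7}}d\tau\le C_*|\alpha_1\alpha_2|$. The first component of $\mathcal S$ satisfies
\begin{equation}\label{eq:total}
\bigg|\frac1{\alpha_1\bar\alpha_2}\iint Y\mathcal S_1\,dY\,d\tau-\frac{\Gamma(\tk)}{2\Re\ts}\bigg|\le C+o(1).
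\end{equation}
Indeed, the range $s\le-L/8$ contributes at most $C_*Le^{-\Re\ts L/4}$, and the range $s\ge0$ at most $C$. In between, the integrand in $\tau$ is $e^{2\Re\ts s}\big(\Gamma(\tk)+O(e^{s/2})+o(1)\big)$, with an implied constant of type $C$. By our choice of $\tk$, the number
\[
a=\frac l{2\sqrt\pi\,k}\iint Y\mathcal S_1\,dY\,d\tau
\]
satisfies $\frac14\frac lk|\alpha_1\alpha_2|\le|a|\le C_*\frac lk|\alpha_1\alpha_2|$. So it has the form claimed for the amplitude.

At the frequency $l$ the potential is small on all of $I_n$, because $l\mu(t_{n-1})\le4t_{n-1}^{3/4}$ and $l/k_n\le t_n^c$. By Corollary~\ref{cor:comp} and \eqref{eq:prod}, and Duhamel's formula on an incomplete step,
\[
\|S_l(\tau_1,\tau_0)-e^{(\tau_1-\tau_0)\cL_0}\|_{X_{1/7}\to X}\le C_*t_n^c\quad\text{for all }\tau_0\le\tau_1\text{ in }\log I_n .
\]
By \eqref{eq:wave}, the source for $\tau\ge-L/4$ and the value of $\theta_1\bar\theta_2$ at $t_{n-1}$ are $O(t_n|a|)$. By \eqref{eq:G}, so is the initial value $(0,-2\theta_1\bar\theta_2)$ of $\chi^\flat$. The rest of the source acts at least $L/8$ units of $\tau$ before the final time. Hence \eqref{eq:L0} shows that $\chi-\cG\Theta$ at time $t_{n-1}$ is $a\,(e_0+O(C_*t_n^c))$ in similarity variables.

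Finally, the energy estimate for $\Theta$, Proposition~\ref{prop:S} and \eqref{eq:reg} give
\[
\|\chi(t_{n-1})\|_{H^3_{1/8}}+\|\Theta(t_{n-1})\|_{H^1_{1/8}}\preceq|\alpha_1\alpha_2|\preceq|a| .
\]
By the choice of $P$, this is at most $\epsilon_{n-1}^{-1/10}|a|$.
\end{proof}

\section{The approximate cascade}\label{sec:cascade}

\noindent
Harmonics created on $I_n$ will be amplified on later intervals, so we have to follow all of them. On $I_n$ we index the modes by integer vectors $\nu=(\nu_{n_0},\dots,\nu_n)$. The mode $\nu$ has frequency $k(\nu)=\sum\nu_jk_j$, and products are convolutions in $\nu$. A family $(\psi_\nu)$ with $\psi_{-\nu}=\bar\psi_\nu$ represents the real function $\sum\psi_\nu e^{ik(\nu)x}$.

Put $|\nu|=\sum|\nu_j|$, and let $\Pi_n$ be the restriction to $\mathbb L_n=\{|\nu|\le k_n^3\}$. We regard $\mathbb L_{n-1}$ as a subset of $\{\nu_n=0\}$. Define $g_j\ge0$ by $e^{g_j}=G_j\epsilon_{j+1}^2/\epsilon_j$, and set
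\[
\lambda_n(t,\nu)=|\nu_n|^{3/4}\Re\sigma(\kappa)\log_+\frac{T_n}t+|\nu_n|\log\frac1t+|\nu|\sqrt{\log\frac1t}
+\sum_{j<n}g_j|\nu_j|+|k_n\nu_n|^{\beta'}\log_+\frac{et}{t_{n-1}} .
\]
This function is even and subadditive in $\nu$, and $\lambda_n\ge|\nu|$. Its first term anticipates the amplification, and its last term records the dissipation.

\begin{lemma}\label{lem:weight}
For $\nu\in\mathbb L_n$ and $t_n\le t'\le t\le t_{n-1}$, the linear propagator from $t'$ to $t$ at frequency $k(\nu)$ has norm $\preceq e^{\lambda_n(t',\nu)-\lambda_n(t,\nu)}$ from $X_{1/5}$ to $X_{2/15}$ and from $X_{1/8}$ to $X_{1/9}$. If $t\ge e^2t'$, the same holds from $X_{1/8}$ to $X_{2/15}$.
\end{lemma}

\begin{proof}
Put $k=k(\nu)$, $j=|\nu_n|$ and $q=j+|\nu|/(2\sqrt{L_n})$. Then $|k|\le qk_n$. The second and third terms of $\lambda_n$ together decrease in $\tau$ at a rate at least $q$.

If $k=0$, the system is triangular and its propagator is $\preceq1$. If $k\ne0$, the factor $kt$ between $z$ and $Z$ is harmless. We cut the interval at the integer values of $\tau$ and apply Proposition~\ref{prop:S}. The prefactor appears only on the two incomplete steps, and it is $\preceq1$. On any step
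\[
C\sqrt{\Delta M_1}\le\Delta q/2+C_*,
\]
and $C_*$ can be replaced by $C$ for $t\ge C_*T_n$. So after $T_n$ the growth is compensated by half of the rate $q$, up to a factor $C_*e^{CL_n}\preceq1$.

Before $T_n$ there are two cases. If $q$ exceeds a suitable constant $C_*$, each full step grows by at most $e^{q}$. Otherwise $j\le C_*$ and $|k|/k_n=j+O(t_n^c)$. The potential is then within $C_*(t_n/t+t_n^c)$ of $\pm j\kappa F$. By Corollary~\ref{cor:comp} and \eqref{eq:prod}, the growth over $i$ steps is at most $C_*e^{i\Re\sigma(j\kappa)}$. By \eqref{eq:harm} the first term of $\lambda_n$ compensates it.

It remains to compensate the last term of $\lambda_n$. For $j\geq1$ it increases on the final step at the rate $(k_nj)^{\beta'}$. If $|k|\ge k_nj/2$, then \eqref{eq:k} gives $M_0\ge c|k|k_n^{-2/A}\ge C_1M_1$. The dissipation rate is then at least $c(k_nj)^{\beta(1-2/A)}\ge(k_nj)^{\beta'}$. If $|k|<k_nj/2$, then $|\nu|\ge k_nj/(2k_{n-1})$, and so $q/2\ge(k_nj)^{\beta'}$.
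\end{proof}

In the following norms the weight $e^{\lambda_n}$ is placed in front of the derivatives:
\[
\|\psi\|_{n,t}=\sum_\nu e^{\lambda_n(t,\nu)}\|\psi_\nu(t)\|_{H^3_{1/8}},\qquad
\tn\psi=\|\psi\|_{n,t_{n-1}}+\sum_\nu\|e^{\lambda_n}\psi_\nu\|_{\cH^2_{1/10}},\qquad
[f]=\sum_\nu\|e^{\lambda_n}f_\nu\|_{\cH^1_{1/5}} .
\]
For families supported in $\mathbb L_n$ we have
\begin{equation}\label{eq:lin}
\tn\psi\preceq\|\psi\|_{n,t_n}+[\cP\psi],\qquad[\cQ(\psi)]\preceq\tn\psi^2,\qquad[\theta^2\psi'']\preceq\tn\psi^3,
\end{equation}
together with the corresponding multilinear bounds. The first estimate follows from Duhamel's formula, Lemma~\ref{lem:weight} and \eqref{eq:reg}. The others follow from the subadditivity of $\lambda_n$ and from $|k(\nu)|\le k_n^4\preceq1$.

\begin{prop}\label{prop:cascade}
For every $\bar n>n_0$ there are real families $\psi^{(n)}$ on $I_n$, for $n_0\le n\le\bar n$, supported in $\mathbb L_n$, such that
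\[
\cP\psi^{(n)}=\Pi_n\cN(\psi^{(n)}),\qquad\tn{\psi^{(n)}}\le\epsilon_n^{4/5},\qquad \psi^{(n)}(t_n)=\Pi_n\psi^{(n+1)}(t_n)\quad(n<\bar n).
\]
At time $T_n$, the coefficient of $e^{ik_nx}$ in $\psi^{(n)}$ has $L^2$ norm at least $2\epsilon_n^{3/2}$.
\end{prop}

\begin{proof}
\emph{Step 1: the main modes.} For $n_0\le j\le n$ let $\nu^{n,j}$ have entries $1$ at the places $j,\dots,n$ and $0$ elsewhere. Its frequency is $k_n+\dots+k_j$, and $\nu^{n,j}-\nu^{n,n}=\nu^{n-1,j}$ for $j<n$.

We define linear solutions $\varphi_{n,j}$ on $I_n$ at these frequencies, issued from prepared states of amplitude one, by descending induction. For $n=\bar n$ they start from $e_0$. For $j<n$, apply Proposition~\ref{prop:transfer} to the pair $(\varphi_{n,j},\varphi_{n,n})$ and write the resulting state as $B_{n,j}G_n^2\varphi_{n-1,j}(t_{n-1})$.

We then define amplitudes by ascending induction:
\[
a_{j,j}=\frac{\epsilon_j}{G_j},\qquad a_{n,j}=\frac{a_{n-1,j}}{B_{n,j}G_n\epsilon_n},\qquad\text{so that}\quad a_{n-1,j}=B_{n,j}G_n^2a_{n,j}\bar a_{n,n}.
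\]
Let $\varphi^{(n)}$ have the component $a_{n,j}\varphi_{n,j}$ at $\nu^{n,j}$ and its conjugate at $-\nu^{n,j}$. By the definition of $g_j$,
\[
|a_{n,j}|\,G_n\,e^{g_j+\dots+g_{n-1}}=\epsilon_n\prod_{i=j+1}^n|B_{i,j}|^{-1}\preceq\epsilon_n,
\]
because $\sum_{i\le n}L_i\le2L_n$. Since $ne^{n\sqrt{L_n}}\preceq1$, it follows that $\|\varphi^{(n)}\|_{n,t_n}\preceq\epsilon_n^{9/10}$.

\emph{Step 2: the error.} We start from $\psi^{(\bar n)}(t_{\bar n})=\varphi^{(\bar n)}(t_{\bar n})$ and show by descending induction that
\begin{equation}\label{eq:ind}
\|\psi^{(n)}-\varphi^{(n)}\|_{n,t_n}\le\epsilon_n^3 .
\end{equation}
Assume \eqref{eq:ind}. By \eqref{eq:lin} and the contraction principle, $\psi^{(n)}$ exists on $I_n$ and has the form $\varphi^{(n)}+\chi+\mathsf r$, where
\[
\cP\chi=\cQ(\varphi^{(n)}),\qquad\chi(t_n)=0,\qquad
\tn{\varphi^{(n)}}\preceq\epsilon_n^{9/10},\qquad\tn\chi\preceq\epsilon_n^{18/10},\qquad\tn{\mathsf r}\preceq\epsilon_n^{27/10}.
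\]
This gives the upper bound. The lower bound follows from the last assertion of Lemma~\ref{lem:wave}.

Let $n>n_0$. The only components of $\Pi_{n-1}\chi(t_{n-1})$ with $\nu_{n-1}\ne0$ are those at $\pm\nu^{n-1,j}$. By construction they form $\varphi^{(n-1)}(t_{n-1})$. So the new error consists of $\Pi_{n-1}\mathsf r$ and of the components of $\chi$ with $\nu_n=\nu_{n-1}=0$.

For $\nu\in\mathbb L_{n-1}$ with $|\nu_{n-1}|=i$, the change of weight is
\[
(\lambda_{n-1}-\lambda_n)(t_{n-1},\nu)=i^{3/4}\log G_{n-1}+iL_{n-1}-ig_{n-1}\le(i^{3/4}-i)\log G_{n-1}+2i\log(1/\epsilon_n).
\]
It vanishes for $i=0$ and is at most $2\log(1/\epsilon_n)$ for $i=1$. For $i\ge2$ it is negative, by \eqref{eq:G} and $i^{3/4}\le0.85\,i$. The new error is therefore $\preceq\epsilon_n^{18/10}+\epsilon_n^{7/10}$. This is at most $\epsilon_n^{1/2}\le\epsilon_{n-1}^3$.
\end{proof}

\section{Correcting the approximate solution}\label{sec:correct}

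\noindent
We now regard $\psi^{(n)}$ as a function on $I_n\times\T\times\R_+$ with Fourier coefficients $\psi^{(n)}_k$. Let $\Lambda=C_0(1+\|U''\|_\infty)$, where $C_0$ is a large absolute constant. Since $\Lambda\le CT^{-1/2}$, we may assume $\Lambda T\le\frac12$. On $I_n$, for $1\le R\le2$, put
\begin{gather*}
\br k=k_n^4+|k|,\qquad W_R(t,k)=\exp\big((R-\Lambda t)\br k^{1/2}\big),\\
\|f\|_{j;R}=\sum_k\|W_R\cosh y\,f_k\|_{\cH^j},\qquad|f|_R=\sum_kW_R(t_n,k)\|\cosh y\,f_k\|_{H^3}.
\end{gather*}

\begin{lemma}\label{lem:res}
One has
\[
\sum_ke^{|k|/k_n}\|\cosh y\,\psi^{(n)}_k\|_{\cH^2}\le\epsilon_n^{3/4},\quad
\|(\cP-\cN)\psi^{(n)}\|_{1;2}\le e^{-k_n},\quad
|(\psi^{(n+1)}-\psi^{(n)})(t_n)|_2\le e^{-k_n}.
\]
\end{lemma}

\begin{proof}
The first bound follows from $\lambda_n\ge|\nu|\ge|k(\nu)|/k_n$. The residual consists of the modes of $\cN(\psi^{(n)})$ with $k_n^3<|\nu|\le3k_n^3$. For these modes $\log W_2\le4k_n^2$, while $\lambda_n\ge k_n^3$.

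The jump consists of the modes $\nu\in\mathbb L_{n+1}\setminus\mathbb L_n$. With $J=k_{n+1}|\nu_{n+1}|$ we have
\[
\log W_2\le2k_n^2+2J^{1/2}+2(k_n|\nu|)^{1/2}\le4k_n^2+2J^{1/2}+\tfrac12|\nu|,\qquad
\lambda_{n+1}(t_n,\nu)\ge J^{\beta'}+|\nu| .
\]
Either $J\ge k_{n+1}$, or $J=0$ and $|\nu|>k_n^3$. Since $\beta'>\frac12$, in both cases $\lambda_{n+1}-\log W_2\ge k_n^2$.
\end{proof}

The next lemma is the Gevrey-$2$ estimate of \cite{DG}, in the form it takes for System \eqref{eq:local}.

\begin{lemma}\label{lem:gev}
Let $1\le R-\iota<R\le2$. Let $\psi^*=\psi^{(n)}+\delta^*$ be real, with $\|\br{\p_x}^4\delta^*\|_{2;R}\le\epsilon_n$. Then the problem
\[
\cP\delta-d\cN(\psi^*)\delta=f,\qquad\delta(t_n)=\delta_{\rm in}
\]
has a solution with $\|\br{\p_x}^4\delta\|_{2;R-\iota}\preceq\iota^{-20}\big(\|f\|_{1;R}+|\delta_{\rm in}|_R\big)$.
\end{lemma}

\begin{proof}
Put $(\mathsf u,\rho)=(U,1)+\psi^*$. The system for $\delta=(\delta_1,\delta_2)$ is
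\begin{align*}
(\p_t+\mathsf u\p_x-\rho^2\p_y^2)\delta_1+\mathsf u_x\delta_1-2\rho\mathsf u''\delta_2&=f_1,\\
(\p_t+\mathsf u\p_x-\rho^2\p_y^2)\delta_2-\rho\,\p_x\delta_1+\rho_x\delta_1-(\mathsf u_x+2\rho\rho'')\delta_2&=f_2 .
\end{align*}
Let $W=W_{R-\iota/2}$ and $\mathsf w(l)=W(l)/W(0)$. By concavity,
\[
W(k+l)\le W(k)\mathsf w(l),\qquad\mathsf w(l)\le\min\big(W(l),e^{|l|/k_n^2}\big).
\]
By Lemma~\ref{lem:res} and the hypothesis,
\begin{equation}\label{eq:coef}
\sum_l(1+|l|)^4\|\mathsf w(l)\psi_l^*\|_{\cH^2}\preceq\epsilon_n^{3/4}.
\end{equation}
The same bound holds in $L^\infty_tW^{2,\infty}_y$. For $\mathsf M=W$ and $\mathsf M=\br k^{1/2}W$, the mean value theorem gives
\begin{equation}\label{eq:comm}
|k|\,|\mathsf M(k+l)-\mathsf M(k)|\le C(1+|l|)^3\mathsf w(l)\,\mathsf M(k)\br k^{1/4}\br{k+l}^{1/4}.
\end{equation}

We estimate $g=\cosh y\,W(\br{\p_x}^{1/2}\delta_1,\delta_2)$ in $L^2(\T\times\R_+)$. All constants in this paragraph are absolute. The time derivative of $W$ produces the term $\Lambda\|\br{\p_x}^{1/4}g\|^2$ on the left. The operator $U\p_x$ is skew-adjoint and commutes with $W$. By \eqref{eq:coef} and \eqref{eq:comm}, the rest of the transport term is bounded by $C\|\br{\p_x}^{1/4}g\|^2$. In the diffusion term we integrate by parts. There is no boundary term, and $\rho^2-1$ is a small multiplier, so we obtain at least $\frac12\|\p_yg\|^2-C\|g\|^2$. The coupling terms $2\rho\mathsf u''\delta_2$ and $\rho\p_x\delta_1$ are both of order $\frac12$ in terms of $g$. They and the remaining terms are bounded by $C(1+\|U''\|_\infty)\|\br{\p_x}^{1/4}g\|^2$.

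If $C_0$ is large, all these terms are absorbed, and
\[
\sup_t\|g\|\preceq\iota^{-1}\big(\|f\|_{1;R}+|\delta_{\rm in}|_R\big).
\]
Next we regard the system as a heat equation with constant coefficients, and apply the $\cH^2$ estimate to each mode at the radius $\tilde R=R-3\iota/4$. By \eqref{eq:coef} and the algebra property of $\cH^1$,
\[
\|\delta\|_{2;\tilde R}\preceq\epsilon_n^{3/4}\|\delta\|_{2;\tilde R}+\|\br{\p_x}\delta\|_{1;\tilde R}+\|f\|_{1;R}+|\delta_{\rm in}|_R .
\]
The first term on the right is absorbed. By interpolation the second can be replaced by $\|\br{\p_x}^2\delta\|_{0;\tilde R}$, which is $\preceq\iota^{-6}\sup_t\|g\|$. Lowering the radius to $R-\iota$ gains $\br{\p_x}^4$ at the cost $\iota^{-8}$.

These estimates hold uniformly for the system projected onto finitely many Fourier modes. They also hold when all terms other than $\p_t-\p_y^2$ are multiplied by a parameter in $[0,1]$. The method of continuity solves the projected system, and a weak limit gives $\delta$.
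\end{proof}

\begin{prop}\label{prop:newton}
Let $1+n^{-2}\le R\le2$, and let $\delta_{\rm in}$ be real with $|\delta_{\rm in}|_R\le2e^{-k_n}$. Then \eqref{eq:psi} has a real solution $\psi^{(n)}+\delta$ on $I_n$ with $\delta(t_n)=\delta_{\rm in}$ and $\|\delta\|_{2;R-n^{-2}}\le e^{-k_n/2}$.
\end{prop}

\begin{proof}
We apply Newton's method, starting from $\psi^{(n)}$. The first increment has datum $\delta_{\rm in}$ and the later ones have datum zero. At step $i\ge0$ we use Lemma~\ref{lem:gev} with $\iota=2^{-i-1}n^{-2}$.

Let $r_i$ be the norm of the data of step $i$. By Lemma~\ref{lem:res}, $r_0\le3e^{-k_n}$. The $i$-th increment is $\preceq2^{20i}r_i$ in the norm of Lemma~\ref{lem:gev}. The next residual is at least quadratic in this increment, so $r_{i+1}\preceq2^{40i}r_i^2$. Since $e^{-k_n}$ is smaller than every power of $t_n$, induction gives $r_i\le2^{-50i}\cdot3e^{-k_n}$. So the hypothesis on $\delta^*$ persists, and the increments sum to the required $\delta$.
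\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\noindent
Let $U_s$ and $b$ be as in Section~\ref{sec:shear}, and let $U_E=U_s(\infty)-b$. Part (i) holds if $n_0$ is large, and $u_s=U-b$ belongs to $C_b^\infty$.

\smallskip\noindent\emph{Existence.}
Fix $\bar n$. We apply Proposition~\ref{prop:newton} successively on $I_{\bar n},\dots,I_{n_0}$, starting from $R=2$ and $\delta_{\rm in}=0$. The total loss of radius is less than one. At time $t_n$, the datum $\delta_{\rm in}$ is the jump of Lemma~\ref{lem:res} plus the final value of the previous correction. The weight used on $I_n$ is smaller than that used on $I_{n+1}$, so this final value has norm at most $t_{n+1}^{-C}e^{-k_{n+1}/2}\le e^{-k_n}$. Thus the proposition applies at each stage.

We obtain a solution $\psi$ of \eqref{eq:psi} on $[t_{\bar n},T]$. It is continuous at the times $t_n$, and by the equation so is $\p_t\psi$. By Lemma~\ref{lem:res}, for every $j$ and uniformly in $\bar n$,
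\begin{equation}\label{eq:final}
\sum_k(1+|k|)^j\|\cosh y\,\psi_k\|_{\cH^2(I_n)}\le C_jk_n^j\epsilon_n^{1/2}\le C_j\,t_n^{N_n^2/2-jN_n}.
\end{equation}
By Proposition~\ref{prop:cascade}, $\|\psi_{k_n}(T_n)\|_{L^2}\ge\epsilon_n^{3/2}$. We let $\bar n\to\infty$ along a subsequence. By compactness the limit solves \eqref{eq:psi} on $(0,T]$ and satisfies both bounds for all $n\geq n_0$. In particular $|\theta|\le\frac12$.

\smallskip\noindent\emph{Smoothness.}
Since $N_n\to\infty$, the right-hand side of \eqref{eq:final} decays faster than every power of $t_n$. Extend $\psi$ by zero to $t\le0$, and extend $U$ smoothly. Then \eqref{eq:psi} holds on $(-1,T]$. All $x$-derivatives of $\cosh y\,\psi$ belong to $\cH^2((-1,T)\times\R_+)$ uniformly in $x$, and hence to the parabolic H\"older space $C^{2+1/4}$.

For fixed $x$, each component of $\p_x^j\psi$ solves a scalar equation with principal part $\p_t-\rho^2\p_y^2$ and a Dirichlet or Neumann condition. Its right-hand side involves only $\p_x^i\psi$ with $i\le j+1$ and $\p_x^i\psi''$ with $i<j$. We apply the Schauder estimates on unit cells, by induction on the order of regularity and, for each order, on $j$. This shows that $\psi$ is smooth and that all its derivatives are $O(e^{-y})$.

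Lemma~\ref{lem:local} now gives a solution $(u,v)\in C_b^\infty$ with datum $U_s$. Put $\mathfrak a=\int_0^\infty(1-\rho^{-1})\,d\eta$. Then $\eta=y+\mathfrak a+O(e^{-y})$, and so $u=U(t,y+\mathfrak a)+O(e^{-y})$, with all derivatives.

\smallskip\noindent\emph{Dependence on $x$.}
Suppose that $\p_xu\equiv0$ on $[0,\delta]$. Then $v=0$ there, and $u=U$ by uniqueness of bounded solutions of the heat equation. By Lemma~\ref{lem:local}, $\eta-y$ is a bounded solution of $D(\eta-y)=0$ with zero initial and boundary values. So $\eta=y$, and $\psi\equiv0$ on $[0,\delta]$. This contradicts $\psi(T_n)\ne0$ for $T_n<\delta$.

Undoing the change of frame of Section~\ref{sec:local} gives (ii) and (iii).\qed

\appendix
\section{The spectrum of a strong dipole}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
The only critical point of $F$ is its non-degenerate maximum $Y_0=\sqrt2$. Put $\hbar=\kappa^{-1/4}$, $Y=Y_0+\hbar\xi$ and $f=e^{Y^2/8}(\hbar^2Z,\theta)$. Then $\hbar^2(\cL_\kappa+i\kappa F(Y_0))$ becomes
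\[
H_\hbar=\p_\xi^2-\hbar^2\Big(\frac{Y^2}{16}+\frac14\Big)-i\frac{F(Y)-F(Y_0)}{\hbar^2}+\begin{pmatrix}\hbar^2&2iF''(Y)\\1&0\end{pmatrix}.
\]
With $d_0=F''(Y_0)/2<0$, its formal limit on $L^2(\R)^2$ is
\[
H_0=\p_\xi^2-id_0\xi^2+\begin{pmatrix}0&4id_0\\1&0\end{pmatrix}.
\]
Let $\lambda_*=|d_0|^{1/2}e^{-i\pi/4}$. The scalar part of $H_0$ is a complex harmonic oscillator. It has compact resolvent and algebraically simple eigenvalues $-(2j+1)\lambda_*$, $j\ge0$ \cite{Da}. The matrix has eigenvalues $\pm2\lambda_*$. So $\lambda_*$ is the only point of the spectrum of $H_0$ in the right half-plane, and it is simple. Put $a=\frac12\Re\lambda_*$.

\smallskip\noindent\emph{Claim.} Let $\hbar\to0$ and $\Re\lambda_\hbar\ge a$. Let $f_\hbar$ be bounded in $L^2$, and suppose that $(\lambda_\hbar-H_\hbar)f_\hbar$ converges in $L^2(\R)$, after extension by zero. Then $(f_\hbar)$ is precompact in $L^2(\R)$.

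\smallskip
The real part of the pairing with $f_\hbar$ bounds $f_\hbar$ in $H^1$, and hence in $L^\infty$. It remains to show that no mass escapes to infinity.

Fix $R>3$ such that $2|F''|\le a^2/4$ for $Y\ge R-1$. In that region the matrix in $H_\hbar$ has norm at most $a/2+\hbar^2$, after conjugation by $\operatorname{diag}(1,a/2)$. A cutoff in $Y$ has $\xi$-derivative $O(\hbar)$. So the localised energy estimate shows that the mass of $f_\hbar$ in $\{Y\ge R\}$ tends to zero.

For $Y\le R$ we use a multiplier as in \cite{We}. The function $Q=\hbar^{-2}(F(Y)-F(Y_0))+\Im\lambda_\hbar$ has at most two zeros. Let $\mathsf s=\operatorname{sgn}(Q)\min(1,\operatorname{dist}(\xi,Q^{-1}(0)))$, which is $1$-Lipschitz. The imaginary part of the pairing with $\mathsf sf_\hbar$ gives $\int|Q\mathsf s||f_\hbar|^2\le C$.

Let $M\ge1$. On each of the two intervals that form $\{Y\le R,\ |\xi|\ge M\}$ we have $|\p_\xi Q|\ge cM$. So in this region $|Q|\ge M^{1/2}$ and $|\mathsf s|\ge M^{-1/4}$ outside a set of measure $CM^{-1/4}$. The mass of $f_\hbar$ in the region is therefore at most $CM^{-1/4}$. This proves the claim.

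\smallskip
If a limit $f$ in the claim is not zero, testing the equation against a fixed test function shows that $\lambda_\hbar$ is bounded along the subsequence. The equation then passes to the limit. Hence all eigenvalues of $H_\hbar$ with real part at least $a$ tend to $\lambda_*$. Also, arguing by contradiction, the resolvents of $H_\hbar$ are uniformly bounded on a small circle around $\lambda_*$. By the claim they converge strongly to those of $H_0$. So the Riesz projection $\Pi_\hbar$ of this circle is non-zero for small $\hbar$, and $H_\hbar\Pi_\hbar$ is uniformly bounded.

Suppose that $\Pi_\hbar$ had rank at least two along a sequence. Take the first two vectors of an orthonormal basis of its range in which $H_\hbar$ is triangular. By the claim, a subsequence of them converges to two orthonormal generalised eigenvectors of $H_0$ for $\lambda_*$. This is impossible, so the rank is one. Thus $\cL_\kappa$ has a dominant eigenvalue, and $\sigma(\kappa)=-i\kappa F(Y_0)+\sqrt\kappa\,(\lambda_*+o(1))$.
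\end{proof}

\end{document}
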